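\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,esint}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\def\Om{\Omega}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Sp{\mathbb{S}^{n-1}}
\def\B{\mathcal{B}}
\def\PP{\mathcal{P}}
\def\dist{\textup{dist}}
\def\ov{\overline}

\begin{document}

\title{Generic regularity of the free boundary for
fully nonlinear obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the obstacle problem for a smooth, convex and uniformly elliptic
fully nonlinear operator. The free boundary is known to be smooth outside a
set of singular points, which can be as large as a hypersurface. We prove
that, in every dimension, this set is empty for an open and dense set of
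boundary data, and for almost every datum. The main tool is a monotonicity
formula for the difference of two solutions, which requires no variational
structure.
\end{abstract}

\section{Introduction}

This paper deals with the fully nonlinear version of a conjecture of
Schaeffer \cite{Sch}, according to which the free boundary in the obstacle
problem is generically smooth.

Let $\Om\subset\R^n$, $n\ge2$, be a bounded open set with smooth boundary.
Let $F$ be a convex function of class $C^\infty$ on the space of symmetric
matrices, such that
\[
F(0)=0,\qquad \lambda I\le DF\le\lambda^{-1}I
\]
for some $\lambda>0$. For a datum $g$ in
$X:=\{g\in C^\infty(\partial\Om):g>0\}$ we denote by $u_g$ the solution of
\begin{equation}\label{obst}
F(D^2u)=\chi_{\{u>0\}},\quad u\ge0\quad\text{in }\Om,
\qquad u=g\quad\text{on }\partial\Om .
\end{equation}
Problems of this kind arise in the optimal stopping of controlled diffusions.

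For the Laplacian, Caffarelli \cite{Caf} showed that the free boundary
$\Om\cap\partial\{u>0\}$ splits into regular points, near which it is a
hypersurface, and singular points, where the contact set $\{u=0\}$ has density
zero. This was extended to \eqref{obst} by Lee \cite{Lee}, and the behaviour
of $u$ at singular points was described by Savin and Yu \cite{SY}. As the
solutions $c\,x_n^2$ show, singular points may fill a hypersurface. One is
thus led to ask:
\begin{itemize}
\item can they be removed by a small perturbation of $g$?
\item are they absent for almost every perturbation?
\end{itemize}

For the Laplacian, positive answers were given by Monneau \cite{Mon} when
$n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} when $n\le4$, and recently by
Kim \cite{Kim} when $n=5$ and by Hu \cite{Hu} when $n=6$ (see \cite{FT} for
the thin obstacle problem). These works study increasing one-parameter
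families of solutions. They compare the dimension of the singular set with the
speed at which it disappears, and this comparison is the source of the
restriction on $n$. The expansions used in \cite{FRS} come from frequency
formulas as in \cite{FS}, which are not available for \eqref{obst}. We know of
no published result of this type for a nonlinear $F$.

We use instead $n+1$ parameters, and solutions which are not ordered. Roughly
speaking, we show that having a singular point at a given place imposes $n+1$
conditions on $g$, while the place itself accounts for only $n$ degrees of
freedom. A count of the same nature appears in \cite{LW} for isolated
singularities of minimal hypersurfaces.

The difficult points are those where the contact set is close to a hyperplane.
There, the difference $\phi$ of two solutions solves a linear equation in
nondivergence form, with an absorption term concentrated near the hyperplane.
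We know nothing about this term except its sign, and the coefficients are
merely bounded near its support. We find a quadratic quantity which is
nevertheless almost monotone in the radius. It is a correction of finite rank
of an expression built on $r^{-n-3}\int_{\partial B_r}\phi^2$. For the
Laplacian, and when one of the two solutions is a polynomial, this integral and
the sign of $\phi\Delta\phi$ were exploited in \cite{Mon,FS}. A related role of
the integer homogeneities in the thin obstacle problem was found in
\cite{FrSa}.

The outcome is that both questions have a positive answer in every dimension
and for every $F$ as above (Theorem \ref{main}). This follows from the
transversality property of Theorem \ref{trans}. On the other hand, singular
points cannot be removed from one-parameter families (Section \ref{secex}).

\section{Preliminaries}

We write $B_r=B_r(0)$, $\phi_\pm=\max(\pm\phi,0)$ and
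$\phi_r(x)=r^{-2}\phi(rx)$.

\subsection{The obstacle problem}

We refer to \cite{Lee,FSh,SY} for the following facts. The solution $u_g$ is
continuous in $\ov\Om$ and satisfies interior $C^{1,1}$ estimates in terms of
its supremum. It is nondegenerate: $\sup_{B_r(x)}u_g\ge cr^2$ whenever
$u_g(x)>0$ and $B_r(x)\subset\Om$. It is the smallest nonnegative function $w$
with $F(D^2w)\le1$ in $\Om$ and $w\ge g$ on $\partial\Om$. Consequently, for
every $x$ the map $g\mapsto u_g(x)$ is nondecreasing, convex, and
$1$-Lipschitz for the uniform norm. The contact set is a compact subset of
$\Om$, and $u_g$ is smooth in the rest of $\ov\Om$ by the Evans-Krylov and
Schauder theories \cite{CC}.

A point of the free boundary is \emph{singular} if the contact set has density
zero there, and \emph{regular} otherwise.

\begin{theorem}[Lee \cite{Lee}; see \cite{KN} for the higher regularity]
\label{lee}
Near a regular point, the contact set is the closure of an open set with
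smooth boundary. If $x$ is a singular point, then $\{u_g=0\}\cap B_r(x)$ is
contained in a slab of width $r\omega(r)$, where $\omega(r)\to0$ as $r\to0$.
The modulus $\omega$ depends only on $n$, $F$, an upper bound for $g$ and a
lower bound for $\dist(x,\partial\Om)$.
\end{theorem}

Let $\PP$ be the compact set of the polynomials $p(x)=\frac12x\cdot Mx$ with
$M\ge0$ and $F(M)=1$. The rank of $p$ is that of $M$, and is at least one.

\begin{theorem}[Savin-Yu \cite{SY}]\label{sy}
If $x$ is a singular point of $u_g$, there exist $p\in\PP$ and $C,\alpha>0$
such that, for small $y$,
\[
|u_g(x+y)-p(y)|\le
\begin{cases}
C|y|^{2+\alpha}&\text{if $p$ has rank one,}\\
C|y|^2\big|\log|y|\big|^{-\alpha}&\text{otherwise.}
\end{cases}
\]
\end{theorem}

For an integer $m\ge2$, let $\Sigma_m$ be the set of the pairs
$(g,x)\in X\times\Om$ with $\dist(x,\partial\Om)\ge1/m$ such that, for some
$p\in\PP$,
\[
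|u_g(x+y)-p(y)|\le m|y|^2\big|\log|y|\big|^{-1/m}
\qquad\text{for }0<|y|<1/m .
\]
We define $\Sigma'_m$ in the same way, with $p$ of rank one and with
$m|y|^{2+1/m}$ on the right-hand side. These sets are closed in $X\times\Om$,
and on each of them $p$ is a continuous function of $(g,x)$. By Theorem
\ref{sy}, if $x$ is singular for $u_g$, then $(g,x)$ belongs to some
$\Sigma'_m$ when $p$ has rank one, and to some $\Sigma_m$ otherwise. We call
such a set a \emph{class} of $(g,x)$.

\begin{lemma}\label{close}
Let $p\in\PP$ and $V=\{p=0\}$. Let $G$ be an operator with the same properties
as $F$ and with $G(D^2p)=1$. Assume that $w\ge0$ solves
$G(D^2w)=\chi_{\{w>0\}}$ in $B_{2r}$, and that $|w-p|\le\delta^4r^2$ there.
If $\delta\le\delta_0$, then
\[
w>0\ \text{ in }B_r\cap\{\dist(\cdot,V)>\delta r\},\qquad
\fint_{B_r}|D^2w-D^2p|^n\le C\delta .
\]
The constants $\delta_0$ and $C$ depend only on $n$, $p$ and the ellipticity
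of $G$.
\end{lemma}

\begin{proof}
If $x\in B_r$ and $\dist(x,V)>\delta r$, then $p\ge c\delta^2r^2>\delta^4r^2$
in $B_{\delta r/2}(x)$. In this ball $w>0$ and $G(D^2w)=G(D^2p)$, so that the
Evans-Krylov estimate for $w-p$ gives $|D^2w(x)-D^2p|\le C\delta^2$. The rest
of $B_r$ has measure at most $C\delta r^n$, and $|D^2w|\le C$ in $B_r$.
\end{proof}

\subsection{Equations with an absorption term}

\begin{definition}
Let $V$ be a proper subspace of $\R^n$. We say that $\phi\in C^{1,1}(B_1)$ is
$\delta$-admissible (with respect to $V$), with source $f$, if
\[
A(x):D^2\phi=\sigma+f\qquad\text{a.e. in }B_1,
\]
where $A$ is measurable and symmetric, $\lambda I\le A\le\lambda^{-1}I$, and
\[
\|A-I\|_{L^n(B_1)}\le\delta,\qquad \sigma\phi\ge0,\qquad
\sigma=0\ \text{ in }\{\dist(\cdot,V)>\delta\}.
\]
\end{definition}

We shall use the Alexandrov-Bakelman-Pucci (ABP) estimate, the local maximum
principle, the weak Harnack inequality and the Krylov-Safonov H\"older
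estimates, in the form given in \cite[Chapter 9]{GT}. If $\Theta$ is smooth
and convex, vanishes on $(-\infty,0]$ and satisfies $\Theta'\le1$, then
$A:D^2\Theta(\pm\phi)\ge-|f|$. By approximation, the local maximum principle
applies to $\phi_\pm$, and the weak Harnack inequality applies to
$\sup\phi_\pm-\phi_\pm$. Notice that H\"older estimates for $\phi$ are
available only away from $V$.

\subsection{A quadratic form on the sphere}

We endow $\Sp$ with its invariant probability measure, and denote by
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of
$L^2(\Sp)$. We set
\[
b:=n+2,\qquad
\B(\eta,\zeta):=\langle\nabla\eta,\nabla\zeta\rangle-2n\langle\eta,\zeta\rangle,
\qquad \B(\eta):=\B(\eta,\eta).
\]
The form $\B$ is diagonalized by the spherical harmonics, with eigenvalue
$(k-2)(k+n)$ in degree $k$. Let $m_n$ be the mean of $|\theta_n|$ on $\Sp$, and
let
\begin{gather*}
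\zeta_0:=|\theta_n|-c_n\theta_n^2\quad\text{with}\quad
c_n:=\frac{n(n+2)}{2(n+1)}\,m_n,\\
\zeta_i:=\theta_i|\theta_n|\quad(1\le i<n),\qquad \zeta_n:=\theta_n .
\end{gather*}
We denote by $Z$ the space of dimension $2n$ spanned by
$\zeta_0,\dots,\zeta_n$ and by the products $\theta_i\theta_n$, $i<n$, and by
$\Pi$ the orthogonal projection onto $Z$. Every $\zeta\in Z$ vanishes on the
equator and is smooth on each closed hemisphere. Hence, integrating by parts,
\begin{equation}\label{propZ}
|\zeta(\theta)|\le C\|\zeta\|\,|\theta_n|,\qquad
|\B(\eta,\zeta)|\le C\|\zeta\|\sup|\eta| .
\end{equation}

\begin{lemma}\label{sphere}
If $\zeta\in Z$ and $\eta\in H^1(\Sp)$ is orthogonal to $Z$ in $L^2$, then
\[
\B(\zeta)\le0\le\B(\eta),\qquad
\B(\eta,\zeta)^2\le b(b-1)\,\|\zeta\|^2\,\B(\eta).
\]
\end{lemma}

\begin{proof}
{\it Step 1.} We show that $\zeta_0$ is orthogonal to the harmonics of degree
two, and that $\B(\zeta_0)<0$. The means of $\theta_n^2$, $|\theta_n|^3$,
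$\theta_n^4$ are $1/n$, $2m_n/(n+1)$, $3/(n(n+2))$. It follows that $\zeta_0$
is orthogonal to $\theta_n^2-1/n$, which is enough since $\zeta_0$ is zonal.
Next, we have $\B(|\theta_n|)=\B(\theta_n)=-(n+1)/n$, and
$\B(\eta,\theta_n^2)=-2\langle\eta,1\rangle$ for every $\eta$. Thus
\[
\B(\zeta_0)=-\frac{n+1}{n}+4c_nm_n-\frac{2c_n^2}{n}
=-\frac{n+1}{n}+m_n^2\,\frac{n(n+2)(3n+2)}{2(n+1)^2}.
\]
For $n=2$ this equals $-3/2+128/(9\pi^2)<0$. In general
$m_{n+2}=\frac{n}{n+1}m_n$, so that $(2n-1)m_n^2$ increases when $n$ is
replaced by $n+2$. Its limit is $4/\pi$, hence $m_n^2\le4/(\pi(2n-1))$. It is
then enough to check that
\[
2n^2(n+2)(3n+2)<\pi(2n-1)(n+1)^3\qquad\text{for }n\ge3 .
\]
Replacing $\pi$ by the smaller number $25/8$, the difference of the two sides
becomes $(2n^4-3n^3+11n^2-25n-25)/8$, which is positive for $n\ge3$.

{\it Step 2.} We decompose functions according to their parity in each of the
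$n$ coordinates. This decomposition is orthogonal for both
$\langle\cdot,\cdot\rangle$ and $\B$, and the $2n$ generators of $Z$ lie in
distinct components. By the Cauchy-Schwarz inequality we may treat each
component separately.

Consider first a component which contains none of
$\zeta_0,\dots,\zeta_{n-1}$. Then $\eta$ has no harmonics of degree less than
two, and $\zeta$ is zero or a spherical harmonic. Hence $\B(\zeta)\le0\le\B(\eta)$
and $\B(\eta,\zeta)=0$.

In the component of $\zeta_i$, $0\le i<n$, the form $\B$ has one simple
negative eigenvalue $-\mu$, with unit eigenfunction $e$, and its positive
eigenvalues are at least $\mu'$, where
\[
(\mu,\mu')=(2n,2n+8)\ \text{ if }i=0,\qquad
(\mu,\mu')=(n+1,n+3)\ \text{ if }i\ge1 .
\]
Let $\zeta=\zeta_i/\|\zeta_i\|$. Then $\B(\zeta)\le0$ and $\zeta$ is orthogonal
to the kernel of $\B$. For $i=0$ this is Step 1. For $i\ge1$ the component
contains only odd degrees, and $\B(\zeta_i)=\B(\theta_i\theta_n)=0$.

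Let $\zeta',\eta'$ be the projections of $\zeta,\eta$ on the positive
eigenspaces. We have $\B(\zeta')\le\mu\langle\zeta,e\rangle^2\le\mu$, and in
particular $\langle\zeta,e\rangle\ne0$. Since $\langle\eta,\zeta\rangle=0$,
\[
|\langle\eta,e\rangle\langle\zeta,e\rangle|=|\langle\eta',\zeta'\rangle|
\le\frac1{\mu'}\sqrt{\B(\eta')\B(\zeta')} .
\]
With $q=\mu/\mu'<1$ we get $\mu\langle\eta,e\rangle^2\le q^2\B(\eta')$, whence
\[
\B(\eta)\ge(1-q^2)\B(\eta'),\qquad
|\B(\eta,\zeta)|\le(1+q)\sqrt{\mu\,\B(\eta')} .
\]
Therefore $\B(\eta,\zeta)^2\le\mu\frac{\mu'+\mu}{\mu'-\mu}\B(\eta)$. The
constant equals $n(n+2)$ if $i=0$, and $(n+1)(n+2)=b(b-1)$ if $i\ge1$.
\end{proof}

\section{Singular points for generic data}

\subsection{The linearized problem}

Fix $g\in X$, and let $u=u_g$, $O=\Om\cap\{u>0\}$ and $L=DF(D^2u):D^2$. Choose
regular values $s_j\downarrow0$ of $u$, smaller than $\min g$, and let
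$O_j=\Om\cap\{u>s_j\}$. For $q\in C^\infty(\ov\Om)$ and
$h\in C^\infty(\partial\Om)$, let $S_j(q,h)$ be the solution of
\[
-Lw=q\ \text{ in }O_j,\qquad w=h\ \text{ on }\partial\Om,\qquad
w=0\ \text{ on }\{u=s_j\},
\]
extended by zero to $\Om$. It is bounded by $C\sup|q|+\sup|h|$, and it is
nondecreasing in $j$ when $q,h\ge0$. By linearity, it converges pointwise for
all $q$ and $h$. We denote the limit by $S(q,h)$, and we let $Ph:=S(0,h)$.

We say that $g$ is a \emph{point of differentiability} if the convex function
$t\mapsto\int_\Om u_{g+t}$ is differentiable at $t=0$. On each line
$\{g+t\}$, only countably many data fail to have this property.

\begin{lemma}\label{diff}
If $g$ is a point of differentiability and $h\in C^\infty(\partial\Om)$, then
$(u_{g+th}-u)/t\to Ph$ in $L^2(\Om)$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Let $\phi^t=(u_{g+th}-u)/t$. By the convexity of $F$, we have
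$tL\phi^t\le F(D^2u_{g+th})-1\le0$ in $O$. Moreover $t\phi^t\ge-s_j$ outside
$O_j$. The maximum principle gives $\phi^t\ge S_j(0,h)-s_j/t$, hence
$\phi^t\ge Ph$. Since $|\phi^t|\le\sup|h|$, it is enough to prove that
\[
J(h):=\lim_{t\downarrow0}\int_\Om\phi^t\ \le\ \int_\Om Ph .
\]
The limit exists and is sublinear in $h$, by convexity.

Assume first that $h\le0$, so that $\phi^t\le0$. For fixed $j$ and small $t$,
we have in $O_j$
\[
F(D^2u_{g+th})=1,\qquad F\big(D^2(u+tS_j(0,h))\big)=1+O(t^2).
\]
By comparison $\phi^t\le S_j(0,h)+O(t)$ in $\Om$. Letting $t\to0$ and then
$j\to\infty$, we find $J(h)=\int Ph$. By assumption, we then have
$J(1)=-J(-1)=\int P1$. For a general $h$ and $c=\sup|h|$, we conclude that
$J(h)\le J(h-c)+cJ(1)=\int Ph$.
\end{proof}

The next lemma is a Runge property, proved by the duality argument of Lax and
Malgrange \cite{Lax,Mal}.

\begin{lemma}\label{runge}
Let $K\subset\Om$ be a closed ball and $q\in C_c^\infty(O\setminus K)$. Assume
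that each connected component of $O\setminus K$ which meets the support of $q$
has a boundary point on $\partial\Om$. Then $S(q,0)$ belongs to the closure in
$L^2(K)$ of $\{Ph:h\in C^\infty(\partial\Om)\}$.
\end{lemma}

\begin{proof}
Let $\mu\in L^2(K)$ be orthogonal to all the functions $Ph$. We extend $L$ to
an elliptic operator with smooth coefficients in the union $\widetilde O$ of
$O$ and a neighbourhood of $\partial\Om$. The formula
\[
\Xi(\xi):=\int_K\mu\,S(\xi|_{\ov\Om},0),\qquad\xi\in C_c^\infty(\widetilde O),
\]
defines a distribution which vanishes outside $\ov\Om$. If
$\xi\in C_c^\infty(\widetilde O\setminus K)$, then
$\xi=S_j(-L\xi,\xi|_{\partial\Om})$ in $\Om$ for large $j$, so that
\[
\Xi(-L\xi)=\int_K\mu\,\big(\xi-P(\xi|_{\partial\Om})\big)=0 .
\]
Thus $L^*\Xi=0$ in $\widetilde O\setminus K$. By elliptic regularity and unique
continuation \cite{Aro}, $\Xi$ vanishes in every component of
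$\widetilde O\setminus K$ which meets $\partial\Om$. Hence $\Xi(q)=0$, that is,
$\mu$ is orthogonal to $S(q,0)$.
\end{proof}

\subsection{A monotonicity formula}

In this subsection $V=\{x_n=0\}$. We have no energy estimate for admissible
functions near $V$. We therefore begin by approximating them with functions
which do satisfy one.

\begin{lemma}\label{approx}
Let $\phi$ be $\delta$-admissible, with $|\phi|\le1$ and
$\|f\|_{L^n(B_1)}\le\delta$, and let $R<1$. There exist a Lipschitz function
$U$ and a function $W$ of class $C^2$ on $\ov B_R$, both bounded by $1$, such
that
\begin{gather}
\sup_{B_R}|U-W|+\|W-\phi\|_{L^2(B_R)}+\int_{B_R}|x_n|\,|\Delta W|
\le C\delta^\gamma,\label{ap1}\\
\Delta(U^2)\ge2|\nabla U|^2-C\delta^\gamma
\quad\text{in the sense of distributions.}\label{ap2}
\end{gather}
Here $\gamma\in(0,1)$ depends only on $n,\lambda$, and $C$ depends also on $R$.
\end{lemma}

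\begin{proof}
We may assume that $\delta$ is small, since otherwise we take $U=W=0$. Let
$\alpha\in(0,1)$ be the Krylov-Safonov exponent, and set
\[
s=\delta^{1/4},\qquad \ell=s^{\alpha/14},\qquad R'=(1+R)/2 .
\]
For $\rho\in\{s,\ell\}$ and $x\in B_{R'+\ell}$, the H\"older estimate in
$B_{\sqrt\rho/2}(x)$ gives
\begin{equation}\label{hold}
|\phi(x)-\phi(y)|\le C\rho^{\alpha/2}\qquad
\text{if }|x_n|\ge\sqrt\rho\ \text{ and }\ |x-y|\le2\rho .
\end{equation}

{\it Step 1.} We claim that for $x\in B_{R'}$
\begin{equation}\label{mean}
\phi_\pm(x)\le\fint_{\partial B_\ell(x)}\phi_\pm+C\ell^3,
\end{equation}
and that
\begin{equation}\label{mean2}
\Big|\phi(x)-\fint_{\partial B_\ell(x)}\phi\Big|\le C\ell^3
\qquad\text{if }|x_n|\ge2\ell .
\end{equation}
Let $w$ be a mollification at scale $s$ of
$y\mapsto\sup_{B_s(y)}\phi_+$. Then $w\ge\phi_+$ and $|D^kw|\le C_ks^{-k}$. By
\eqref{hold}, $w\le\phi_+ +Cs^{\alpha/2}$ outside the slab
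$\{|y_n|<\sqrt s\}$. This slab contains a fraction at most
$C(\sqrt s/\ell)^{1/2}\le C\ell^3$ of the sphere $\partial B_\ell(x)$.

Let $h\ge0$ be the harmonic function in $B_\ell(x)$ with boundary values $w$.
By the Schauder estimates, $|D^2h|\le Cs^{-3}$. In the set $\{\phi>h\}$ we have
$\phi>0$, hence $\sigma\ge0$ and
\[
A:D^2(\phi-h)\ge f-(A-I):D^2h .
\]
The ABP estimate gives $\phi_+(x)\le h(x)+C\delta s^{-3}=h(x)+Cs$. Since $h(x)$
is the mean of $w$ on $\partial B_\ell(x)$, we obtain \eqref{mean} for
$\phi_+$, and similarly for $\phi_-$. If $|x_n|\ge2\ell$, then $\sigma=0$ in
$B_\ell(x)$, and the same argument applies to $\pm\phi$ in place of $\phi_\pm$.
This gives \eqref{mean2}.

{\it Step 2.} For $x\in B_{R'}$ and $r\le1-R'$, let
$\pi(r)=\sup_{B_r(x)}\phi_+\cdot\sup_{B_r(x)}\phi_-$. One of the functions
$\phi_\pm$ vanishes on at least half of $B_{r/2}(x)$. For this function, the
weak Harnack inequality gives
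\[
\sup_{B_{r/2}(x)}\phi_\pm\le(1-c)\sup_{B_r(x)}\phi_\pm+C\delta .
\]
Hence $\pi(r/2)\le(1-c)\pi(r)+C\delta$. Iterating, we find
$\pi(\ell)\le\kappa^2$, where $\kappa=C\ell^{\gamma_1}$ and
$\gamma_1=\gamma_1(n,\lambda)>0$.

{\it Step 3.} Let $k_\ell$ be $2n\ell^{-2}$ times the Green function of
$B_\ell$ with pole at the origin. It is a probability density. The functions
$w^\pm=k_\ell*\phi_\pm$ take values in $[0,1]$, and satisfy in $B_{R'}$
\[
\Delta w^\pm(x)=\frac{2n}{\ell^2}
\Big(\fint_{\partial B_\ell(x)}\phi_\pm-\phi_\pm(x)\Big)\ge-C\ell .
\]
They are of class $C^2$, because their Laplacians are Lipschitz. Testing
against a cutoff function, we get $\int_{B_R}|\Delta w^\pm|\le C$. We set
\[
W=w^+-w^-,\qquad U^\pm=(w^\pm-\kappa)_+,\qquad U=U^+-U^- .
\]
Then $|U-W|\le\kappa$, and \eqref{hold} gives
$\|W-\phi\|_{L^2(B_R)}\le C(\ell^{\alpha/2}+\ell^{1/4})$. By \eqref{mean2},
$|\Delta W|\le C\ell$ where $|x_n|\ge2\ell$, so that
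$\int_{B_R}|x_n||\Delta W|\le C\ell$. This proves \eqref{ap1}.

By Step 2 we have $\min(w^+,w^-)\le\kappa$, that is, $U^+U^-=0$. Hence
\[
\Delta(U^2)=2|\nabla U|^2+2U^+\Delta w^+ +2U^-\Delta w^-
\ge2|\nabla U|^2-C\ell ,
\]
which gives \eqref{ap2}.
\end{proof}

We can now introduce the monotone quantity. Fix $\tau>0$ with
$\tau^2\le1/(4nb)$. Let $\rho$ be a smooth even probability density on $\R$,
supported in $[-\tau,\tau]$ and nonincreasing on $[0,\tau]$. To a function
$\phi$ on $B_1$ we associate
\[
\psi(t,\theta)=e^{-2t}\phi(e^t\theta),\qquad
\bar\psi=\rho*\psi,\qquad H=\rho*\|\psi\|^2,\qquad z=\Pi\bar\psi ,
\]
where the convolutions are in the variable $t$. Denoting by a prime the
derivative in $t$, we let, for $t<-\tau$,
\begin{align*}
Q&:=\tfrac12(H'+bH)-\tfrac1b\|z'+bz\|^2+\tfrac1b\B(z),\\
E&:=\|\bar\psi'\|^2+\big(H-\|\bar\psi\|^2\big).
\end{align*}
Both terms of $E$ are nonnegative. Thanks to the convolution, $Q(t)$, $Q'(t)$
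and $E(t)$ are quadratic forms in $\phi$ which are continuous for the norm of
$L^2(B_{e^{t+\tau}}\setminus B_{e^{t-\tau}})$. Replacing $\phi$ by $\phi_r$
amounts to a translation in $t$.

\begin{proposition}\label{mono}
Let $\phi$ be $\delta$-admissible, with $|\phi|\le1$ and
$\|f\|_{L^n(B_1)}\le\delta$. Then
\[
Q'(-2\tau)\ \ge\ \frac1{4b}E(-2\tau)-C\delta^\gamma ,
\]
where $C$ depends only on $n$, $\lambda$ and $\rho$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{approx} with $R=e^{-\tau/2}$. By \eqref{ap1} and the
continuity just mentioned, it is enough to prove the inequality for $U$. In
this proof all the quantities thus refer to $U$, and after convolution they are
evaluated at $t=-2\tau$.

Averaging \eqref{ap2} on spheres, we get, in a neighbourhood of
$[-3\tau,-\tau]$,
\begin{equation}\label{energy}
\tfrac12(\|\psi\|^2)''+\tfrac b2(\|\psi\|^2)'+2n\|\psi\|^2
\ge\|\psi'\|^2+\|\nabla_\theta\psi\|^2-C\delta^\gamma .
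\end{equation}
Let $\mathcal D=\rho*\|\psi'\|^2$. By Jensen's inequality and the monotonicity
of $\rho$,
\begin{equation}\label{poinc}
\begin{gathered}
\|z'\|^2\le\|\bar\psi'\|^2\le\mathcal D,\\
H-\|\bar\psi\|^2\le\int\rho(s)\|\psi(t-s)-\psi(t)\|^2ds\le\tau^2\mathcal D .
\end{gathered}
\end{equation}
Taking the convolution of \eqref{energy} with $\rho$, and using Jensen's
inequality again, we obtain
\begin{equation}\label{eqH}
\tfrac12(H''+bH')\ge(1-2n\tau^2)\mathcal D+\B(\bar\psi)-C\delta^\gamma .
\end{equation}

In the variables $(t,\theta)$, the Laplacian of $e^{2t}v(t,\theta)$ is
$v''+bv'+\Delta_\theta v+2nv$. We write this identity for $W$, multiply it by
$\zeta\in Z$, integrate on the sphere and take the convolution with $\rho$. By
\eqref{propZ} and \eqref{ap1}, the term containing $\Delta W$ is
$O(\delta^\gamma)\|\zeta\|$, and so is the error made when $W$ is replaced by
$U$ in the other terms. Therefore
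\begin{equation}\label{eqz}
\langle z''+bz',\zeta\rangle=\B(\bar\psi,\zeta)+O(\delta^\gamma)\|\zeta\|
\qquad\forall\zeta\in Z .
\end{equation}

Let $\eta=\bar\psi-z$. From \eqref{eqH}, and \eqref{eqz} with $\zeta=z'+bz$, we
deduce
\begin{align*}
Q'+C\delta^\gamma
&\ge(1-2n\tau^2)\mathcal D+\B(\bar\psi)-2\B(\bar\psi,z)
-\tfrac2b\B(\bar\psi,z')+\tfrac2b\B(z,z')\\
&=(1-2n\tau^2)\mathcal D+\B(\eta)-\B(z)-\tfrac2b\B(\eta,z').
\end{align*}
By Lemma \ref{sphere}, $\B(z)\le0$ and
$\frac2b\B(\eta,z')\le\B(\eta)+(1-\frac1b)\|z'\|^2$. With \eqref{poinc}, this
yields
\[
Q'+C\delta^\gamma\ge\Big(\frac1b-2n\tau^2\Big)\mathcal D
\ge\frac{\mathcal D}{2b}\ge\frac{E}{4b}.\qedhere
\]
\end{proof}

\subsection{Differences which vanish at the origin}

We now show that certain boundary values cannot be attained by limits of
admissible functions which are small at the origin.

\begin{proposition}\label{top}
Let $V=\{x_n=0\}$, $\beta\in(0,1]$ and $\e_k\to0$. Let $\phi^k$ be functions
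with $\phi^k(x)=o(|x|^2)$ as $x\to0$. Assume that, for every $r\le1$,
$(\phi^k)_r$ is $\e_kr^\beta$-admissible, with a source of norm at most
$\e_kr^\beta$ in $L^n(B_1)$. Assume also that $\phi^k\to\phi$ in
$L^2_{loc}(B_1)$, where $\phi$ is bounded and continuous on
$\ov B_1\setminus V$, and coincides on $\partial B_1\setminus V$ with some
$\zeta\in Z$. Then $\zeta=0$.
\end{proposition}

\begin{proof}
{\it Step 1.} We fix $\tau$ and $\rho$, and prove a bound near the origin which
is uniform in $k$. By the local maximum principle, the functions $\phi^k$ are
uniformly bounded in $B_{e^{-\tau}}$. Let $s=\beta\gamma/4$ and
\[
M_k=1+\sup_{0<|x|\le e^{-\tau}}|x|^{s-2}|\phi^k(x)|<+\infty .
\]
For $t\le-3\tau$ and $r=e^{t+2\tau}$, we apply Proposition \ref{mono} to
$r^sM_k^{-1}(\phi^k)_r$. The quantities associated with $\phi^k$ then satisfy
\begin{equation}\label{almost}
Q_k'(t)\ge\frac1{4b}E_k(t)-C\e_k^\gamma M_k^2e^{2st}\qquad
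\text{for }t\le-3\tau .
\end{equation}
We have $Q_k(-3\tau)\le C$, and $Q_k(t)\to0$ as $t\to-\infty$ because
$\phi^k=o(|x|^2)$. Hence
\[
\int_{-\infty}^{-3\tau}E_k\le C(1+\e_k^\gamma M_k^2).
\]
The first term of $E_k$ controls $\|\bar\psi_k\|^2$ through the Cauchy-Schwarz
inequality, and the second one controls $H_k-\|\bar\psi_k\|^2$. We get
\[
\int_{t-1}^{t+1}H_k\le C(1+\e_k^\gamma M_k^2)\,|t|\qquad\text{for }t\le-2 .
\]
By the local maximum principle, the same bound holds for
$\sup_\theta|\psi_k(t,\theta)|^2$. Since $|t|e^{2st}$ is bounded for $t\le0$, we
find $M_k^2\le C(1+\e_k^\gamma M_k^2)$. Thus $M_k\le C$ for large $k$.

{\it Step 2.} Integrating \eqref{almost} from $-\infty$ we now get
$Q_k\ge-C\e_k^\gamma$. The quantity $Q$ associated with the limit $\phi$ is
therefore nonnegative for $t\le-3\tau$. Let $N=H-\|z\|^2\ge0$. Since
$\B(z)\le0$,
\begin{align*}
0\le Q&\le\tfrac12(N'+bN)
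-\Big(\tfrac b2\|z\|^2+\langle z,z'\rangle+\tfrac1b\|z'\|^2\Big)\\
&\le\tfrac12(N'+bN)-\tfrac b4\|z\|^2 .
\end{align*}
Hence $e^{bT}N(T)\ge\frac b2\int_{-1}^Te^{bt}\|z\|^2dt$ for $-1<T\le-3\tau$.
The map $t\mapsto\psi(t)$ is continuous from $[-1,0]$ to $L^2(\Sp)$, by
dominated convergence. Letting $\tau\to0$, and then $T\to0$, we obtain
\[
\frac b2\int_{-1}^0e^{bt}\|\Pi\psi(t)\|^2dt\le\|\zeta-\Pi\zeta\|^2=0 .
\]
It follows that $\zeta=\Pi\psi(0)=0$.
\end{proof}

When $V$ has higher codimension the absorption term disappears in the limit,
and a three-ball argument in the style of \cite{Sim} is sufficient.

\begin{proposition}\label{low}
Let $\dim V\le n-2$ and $\e_k\to0$. Let $\phi^k$ be functions with
$\phi^k(x)=O(|x|^2)$ as $x\to0$, such that $(\phi^k)_r$ is $\e_k$-admissible
with zero source for every $r\le1$. Assume that $\phi^k\to\phi$ in
$L^2_{loc}(B_1)$, where $\phi$ is bounded and continuous on
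$\ov B_1\setminus V$, and coincides on $\partial B_1\setminus V$ with an affine
function $\zeta$. Then $\zeta=0$.
\end{proposition}

\begin{proof}
Consider any sequence of $\e_k$-admissible functions with zero source, bounded
in $L^2_{loc}(B_1)$. It is locally bounded, and locally equicontinuous outside
$V$, so that a subsequence converges in $L^2_{loc}(B_1)$. Comparing with
harmonic functions by means of the ABP estimate, we see that the limit is
harmonic outside $V$. Being locally bounded, it is harmonic in $B_1$, because
$V$ has zero capacity. In particular $\phi$ is harmonic, and $\phi=\zeta$.

Let $\mu_k(r)=\fint_{B_r}(\phi^k)^2$. We claim that for large $k$ and all
$r\le1$,
\[
8\mu_k(r/2)>\mu_k(r)\quad\Longrightarrow\quad 8\mu_k(r/4)>\mu_k(r/2).
\]
Otherwise, after rescaling and normalizing, we find a harmonic function whose
means satisfy $\mu(1)\le8$, $\mu(1/2)=1$ and $\mu(1/4)\le1/8$. Now
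$\mu(r)=\sum_ja_jr^{2j}$ with $a_j\ge0$, so that $\mu(1/2)^2\le\mu(1)\mu(1/4)$,
with equality only if the sum has a single term. We get $4^j=8$ for an integer
$j$, which is absurd.

Since $\mu_k(r)=O(r^4)$, iterating the claim shows that
$8\mu_k(r/2)\le\mu_k(r)$ for all $r\le1$. For $r<1$ this inequality passes to
the limit. The means of an affine function satisfy $4\mu(r/2)\ge\mu(r)$, hence
$\zeta=0$.
\end{proof}

\subsection{Transversality and generic regularity}

\begin{theorem}\label{trans}
Let $Y\subset C^\infty(\partial\Om)$ be dense in $C(\partial\Om)$. Let $g$ be a
point of differentiability, $\bar x$ a singular point of $u_g$, and $\Sigma$ a
class of $(g,\bar x)$. Then there exist $h_0,\dots,h_n\in Y$ and $N\in\N$ with
the following property. If $a\in\R^{n+1}$, $|a|+|x-\bar x|<1/N$ and
$(g+\sum_ia_ih_i,x)\in\Sigma$, then
\[
|a|\le N|x-\bar x| .
\]
In particular, $h_0,\dots,h_n$ are linearly independent.
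\end{theorem}

\begin{proof}
Let $u=u_g$, let $p$ be its polynomial at $\bar x$, and let $V=\{p=0\}$. After
an affine change of variables we may assume that $\bar x=0$ and $DF(D^2p)=I$.
When $p$ has rank one, we may also assume that $p(x)=\frac12(\nu\cdot x)^2$
with $\nu$ parallel to $e_n$. This only modifies $\lambda$ and the constants in
the definition of $\Sigma$. In the case of rank one, $\zeta_0,\dots,\zeta_n$
are the functions of Section 2.3. Otherwise, we use the same symbols for
$1,\theta_1,\dots,\theta_n$.

{\it Step 1.} We construct a sequence of candidates for $(h_0,\dots,h_n)$. For
$k\ge2$ let
\[
\Gamma_k=\{r_k\le|x|\le2r_k,\ \dist(x,V)\ge|x|/k\},\qquad
K_k=\ov B_{(1-1/k)r_k}.
\]
Since $u_r\to p$ locally uniformly, we can choose $r_k\to0$ so that
$\Gamma_k\subset O$ and
\[
u(\pm2r_ke)>\sup_{B_{r_k}}u ,
\]
where $e$ is a maximum point of $p$ on $\Sp$. Each component of $\Gamma_k$
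contains one of the points $\pm2r_ke$. The function $u$ has no local maximum in
$O$, because $F(D^2u)=1$ there. Hence each component of $O\setminus K_k$ which
meets $\Gamma_k$ has a boundary point on $\partial\Om$.

For large $j$, we solve $Lw=0$ in $O_j\setminus\Gamma_k$, with $w=0$ on
$\partial O_j$ and $w(x)=\zeta_i(x/|x|)$ on $\Gamma_k$. This is possible since
the domain satisfies an exterior cone condition \cite[Theorem 9.30]{GT}. Along
a subsequence, the solutions converge as $j\to\infty$, locally uniformly in
$O$, to a function $\Phi_{k,i}$ bounded by $\sup|\zeta_i|$. We extend it by
zero on the contact set.

Let $\chi$ be a smooth function which vanishes near $\Gamma_k$, and equals $1$
outside a small neighbourhood of $\Gamma_k$ compactly contained in
$O\setminus K_k$. Each of the solutions above satisfies
$\chi w=S_j(-L(\chi w),0)$. By the interior estimates, in the limit we get
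$\chi\Phi_{k,i}=S(q,0)$, where $q$ is smooth and supported near $\Gamma_k$. By
Lemma \ref{runge} and the density of $Y$, there exists $h_{k,i}\in Y$ such that
\[
\|(Ph_{k,i})_{r_k}-\Phi_{k,i}(r_k\,\cdot)\|_{L^2(B_{1-1/k})}\le1/k .
\]
By the interior and boundary H\"older estimates, the functions
$\Phi_{k,i}(r_k\,\cdot)$ are equicontinuous, for large $k$, on each compact
subset of $\ov B_1\setminus V$. Up to a subsequence, we thus have
\begin{equation}\label{limP}
(Ph_{k,i})_{r_k}\to\Phi_i\qquad\text{in }L^2_{loc}(B_1),
\end{equation}
where $\Phi_i$ is bounded and continuous on $\ov B_1\setminus V$, and equals
$\zeta_i$ on $\partial B_1\setminus V$.

Assume by contradiction that none of the families $(h_{k,0},\dots,h_{k,n})$ has
the required property. Then, for each fixed $k$, there exist $a^j\to0$ and
$x_j\to0$ such that
\[
|a^j|>j|x_j|,\qquad (g_j,x_j)\in\Sigma,\qquad
\text{where }g_j:=g+\sum_ia^j_ih_{k,i}.
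\]
The polynomials $p_j$ associated with $(g_j,x_j)$ converge to $p$.

{\it Step 2.} Suppose that $p$ has rank at least two, and let
$v_j=u_{g_j}(x_j+\cdot)$. We have
\begin{equation}\label{lin}
\begin{gathered}
A:D^2(v_j-u)=F(D^2v_j)-F(D^2u),\\
A:=\int_0^1DF\big(sD^2v_j+(1-s)D^2u\big)\,ds,
\end{gathered}
\end{equation}
and $|A-I|\le C(|D^2v_j-D^2p|+|D^2u-D^2p|)$ near the origin. The right-hand
side of the equation is $\sigma=\chi_{\{v_j>0\}}-\chi_{\{u>0\}}$, and
$\sigma(v_j-u)\ge0$. By the definition of $\Sigma$,
\[
|v_j-p|+|u-p|\le C\Big(|D^2p_j-D^2p|+\big|\log|x|\big|^{-1/m}\Big)|x|^2
\]
in a fixed ball. By Lemma \ref{close} there is a sequence $\e_k\to0$ such that,
for large $k$ and for $j$ large depending on $k$, the function $(v_j-u)_r$ is
$\e_k$-admissible with zero source for all $r\le r_k$. Moreover
$v_j-u=O(|x|^2)$.

Up to a subsequence, $a^j/|a^j|$ converges to a unit vector $\bar a^k$. We use
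Lemma \ref{diff}, the Lipschitz dependence on the datum, the continuity of
translations in $L^2$, and the bound $|u(x_j+\cdot)-u|\le C|x_j|=o(|a^j|)$.
They give
\[
\frac{v_j-u}{|a^j|}\ \longrightarrow\ \sum_i\bar a^k_i\,Ph_{k,i}
\qquad\text{in }L^2(B_{r_k})\text{ as }j\to\infty .
\]
Let $\phi^k=|a^j|^{-1}(v_j-u)_{r_k}$, with $j=j(k)$ large enough. By
\eqref{limP}, a subsequence converges in $L^2_{loc}(B_1)$ to
$\sum_i\bar a_i\Phi_i$, with $|\bar a|=1$. This contradicts Proposition
\ref{low}.

{\it Step 3.} Suppose that $p$ has rank one. Then
$p_j(x)=\frac12(\nu_j\cdot x)^2$, where we can choose $\nu_j\to\nu$. Since
$DF(\nu\otimes\nu)=I$,
\begin{equation}\label{tang}
0=F(\nu_j\otimes\nu_j)-F(\nu\otimes\nu)
=2\nu\cdot(\nu_j-\nu)+O(|\nu_j-\nu|^2).
\end{equation}
We align the two polynomials by setting
\[
T_jx=x-\frac{(\nu_j-\nu)\cdot x}{|\nu_j|^2}\,\nu_j,\qquad
v_j(x)=u_{g_j}(x_j+T_jx).
\]
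Then $p_j\circ T_j=p$, and by the definition of $\Sigma$ we have, in a fixed
ball,
\begin{equation}\label{rate}
|v_j-p|+|u-p|\le C|x|^{2+1/m}.
\end{equation}

The function $v_j$ solves $F_j(D^2v_j)=\chi_{\{v_j>0\}}$, where
$F_j(M)=F(T_j^{-\top}MT_j^{-1})$. The difference $F-F_j$ vanishes at $D^2p$,
and its gradient is $O(|\nu_j-\nu|)$ on bounded sets. Hence \eqref{lin} holds
with right-hand side $\sigma+f$, where $\sigma$ is as before and
\[
f=(F-F_j)(D^2v_j),\qquad |f|\le C|\nu_j-\nu|\,|D^2v_j-D^2p| .
\]
Let $\beta=1/(4mn)$. By \eqref{rate} and Lemma \ref{close}, for all small $r$
and large $j$ the function $(v_j-u)_r$ is $Cr^\beta$-admissible, with a source
of norm at most $C|\nu_j-\nu|r^\beta$. The constant $C$ and the range of $r$ do
not depend on $j$ or $k$.

Let $t_j=|a^j|+|\nu_j-\nu|$. Up to a subsequence,
$(a^j,\nu_j-\nu)/t_j\to(\bar a^k,\xi^k)$, with $|\bar a^k|+|\xi^k|=1$. By
\eqref{tang}, $\xi^k\cdot\nu=0$. We write
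\[
v_j(x)-u(x)=(u_{g_j}-u)(x_j+T_jx)+\big(u(x_j+T_jx)-u(x)\big).
\]
We treat the first term as in Step 2, and for the second one we use that $u$ is
$C^1$ and $x_j=o(t_j)$. As $j\to\infty$ we obtain
\[
\frac{v_j-u}{t_j}\ \longrightarrow\
\sum_i\bar a^k_i\,Ph_{k,i}-(\xi^k\cdot x)\,\frac{\nu\cdot\nabla u}{|\nu|^2}
\qquad\text{in }L^2(B_{r_k}).
\]
Let $\phi^k=t_j^{-1}(v_j-u)_{r_k}$, with $j=j(k)$ large enough. By \eqref{limP},
and since $u_{r_k}\to p$ in $C^1(\ov B_1)$, a subsequence converges in
$L^2_{loc}(B_1)$ to
\[
\phi=\sum_i\bar a_i\Phi_i-(\xi\cdot x)(\nu\cdot x),\qquad
|\bar a|+|\xi|=1,\qquad\xi_n=0 .
\]
The boundary value of $\phi$ is a nonzero element of $Z$. Since
$\phi^k=o(|x|^2)$ by \eqref{rate}, this contradicts Proposition \ref{top} with
$\e_k=Cr_k^\beta$.

The last assertion follows by taking $x=\bar x$.
\end{proof}

\begin{theorem}\label{main}
Let $n\ge2$, and let $F$ be smooth, convex and uniformly elliptic, with
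$F(0)=0$. Let $\mathcal R$ be the set of the data $g\in X$ for which $u_g$ has
no singular points, so that the free boundary is a smooth compact hypersurface,
possibly empty.
\begin{itemize}
\item[(i)] The set $\mathcal R$ is open in $X$ for the uniform topology, and
dense in $X$ for the $C^\infty$ topology.
\item[(ii)] Let $g\in X$, and let $(\varphi_l)_{l\ge0}$ be smooth functions
whose span is dense in $C(\partial\Om)$, with $\varphi_0$ a nonzero constant.
Assume that $\sum_l\|\varphi_l\|_{C^k}<+\infty$ for every $k$, and that
$\sum_l\sup|\varphi_l|<\min g$. Then
\[
g_t:=g+\sum_lt_l\varphi_l\ \in\ \mathcal R
\]
for almost every $t\in[-1,1]^\N$, with respect to the product of the normalized
Lebesgue measures.
\end{itemize}
\end{theorem}

\begin{proof}
We begin with (ii). Let $\mathcal C=[-1,1]^\N$. Fix one of the sets $\Sigma_m$,
$\Sigma'_m$, and let $\mathcal S$ be the compact set of the pairs
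$(t,x)\in\mathcal C\times\Om$ such that $(g_t,x)$ belongs to it. Fix also an
integer $N$, and linearly independent sequences $y^0,\dots,y^n$, each with
rational entries and finite support. For $a\in\R^{n+1}$ we write
$a\cdot y=\sum_ia_iy^i$. Let $\mathcal G$ be the set of the pairs
$(t,x)\in\mathcal S$ such that
\[
(t+a\cdot y,x')\in\mathcal S,\quad|a|+|x'-x|<1/N
\qquad\Longrightarrow\qquad|a|\le N|x'-x| .
\]
The set $\mathcal S\setminus\mathcal G$ is the projection of a relatively open
subset of a compact metric space, hence it is $\sigma$-compact. Thus
$\mathcal G$ is a Borel set. Its projection $\mathcal G'$ on $\mathcal C$ is
analytic, and therefore measurable.

For every $t$, the set $\{(a,x):(t+a\cdot y,x)\in\mathcal G\}$ is a countable
union of graphs of Lipschitz maps $x\mapsto a$, defined on subsets of $\R^n$.
Hence $\{a:t+a\cdot y\in\mathcal G'\}$ is negligible in $\R^{n+1}$. Since the
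sequences $y^i$ involve only finitely many coordinates, Fubini's theorem shows
that $\mathcal G'$ is negligible.

There are countably many sets $\mathcal G'$. We apply Theorem \ref{trans},
taking for $Y$ the set of the finite rational combinations of the functions
$\varphi_l$. It shows that these sets cover all the $t$ for which $g_t$ is a
point of differentiability and $g_t\notin\mathcal R$. Finally, $g_t$ is a point
of differentiability for almost every $t$, by Fubini's theorem in the variable
$t_0$. This proves (ii).

Multiplying all the functions $\varphi_l$ by a small constant, we obtain the
density of $\mathcal R$. To prove that it is open, let $g_j\to g\in\mathcal R$
uniformly, and assume that $u_{g_j}$ has a singular point $x_j$. Up to a
subsequence $x_j\to x$, with $u_g(x)=0$. The point $x$ is either regular or
interior to the contact set. In both cases, for all small $r$, the set
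$\{u_g=0\}\cap B_r(x)$ contains a ball of radius $r/4$. By nondegeneracy,
$u_{g_j}$ vanishes in the concentric ball of radius $r/8$ for large $j$. If $r$
is small enough, this contradicts Theorem \ref{lee} in $B_{2r}(x_j)$.
\end{proof}

\begin{remark}\rm
By (ii) and Fubini's theorem, on almost every segment parallel to the constants
almost every datum belongs to $\mathcal R$. We do not claim this for
\emph{every} such segment. For the Laplacian in dimension $n\le6$, that
stronger property is contained in \cite{FRS,Kim,Hu}.
\end{remark}

\subsection{A counterexample for families}\label{secex}

We conclude by showing that $X\setminus\mathcal R$ disconnects $X$. Hence
Theorem \ref{main} has no analogue for paths of data.

Let $w$ solve $F(D^2w)=1$ in $\Om$, with $w=0$ on $\partial\Om$. If $\min g$ is
large, then $u_g\ge w+\min g>0$ and the contact set is empty. If $\max g$ is
small, the contact set is not empty, by nondegeneracy. Let $(g_s)_{s\in[0,1]}$
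be any continuous path in $X$ from a datum of the first kind to a datum of the
second kind, and let $s_0$ be the first parameter for which the contact set is
not empty.

The function $u_{g_{s_0}}$ is a uniform limit of solutions of $F(D^2u)=1$, so
it solves the same equation in $\Om$. Since $D^2u_{g_{s_0}}=0$ almost
everywhere on the contact set, this set is negligible. All its points are thus
singular, and $g_{s_0}\notin\mathcal R$.

\end{document}
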